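\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[cmtip, all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\A}{{\mathbb A}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\red}{{\rm red}}

\begin{document}
\title{On the $cdh$-descent criterion in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Zariski sheaf of spectra satisfies descent for all abstract
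blow-ups as soon as it does so for closed covers and for blow-ups along
regular sequences of length two. This proves Haesemeyer's criterion for
$cdh$-descent over every quasi-compact and quasi-separated base, with weaker
hypotheses and with no resolution of singularities. We also prove the
corresponding criterion for pro-$cdh$-descent over every Noetherian base.
\end{abstract}

\maketitle

\section{Introduction}
Most of what is known about the negative $K$-theory of singular schemes comes
from descent along abstract blow-ups. Such descent is hard to verify directly.
The blow-ups which one can compute are those along regular embeddings, and
these are very special. It is therefore natural to ask if they control all the
others. In characteristic zero, the answer is the following theorem, which rests
on an argument of Haesemeyer \cite{Haes}.

\begin{thm}[{\cite[Theorem~3.12]{CHSW}}]\label{thm:Haes}
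Let $\sE$ be a presheaf of spectra on the schemes of finite type over a field of
characteristic zero. If $\sE$ is nil-invariant and satisfies excision, Nisnevich
descent and descent for blow-ups along regular sequences, then it satisfies
$cdh$-descent.
\end{thm}

This criterion led to the proof of Weibel's conjecture in characteristic zero
\cite{CHSW}. Its proof uses a strong form of Hironaka's theorem. Krishna
\cite[Theorem~3.1]{Krishna} and Geisser--Hesselholt \cite{GH} carried the
argument over to infinite perfect fields, assuming resolution of singularities,
and Morrow \cite{Morrow} extended it to quasi-excellent $\mathbb Q$-schemes.

Later work obtained unconditional results by asking more of the presheaf.
Cisinski \cite{Cis} treated theories represented by motivic spectra.
Kerz--Strunk--Tamme \cite{KST} proved pro-$cdh$-descent for $K$-theory, and
with it Weibel's conjecture, by evaluating $K$-theory on derived blow-ups. Their
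method was developed further in \cite{LT} and \cite{KeST}. The result closest to
ours is the criterion of Khan \cite[Theorem~5.6]{Khan}. It holds over any base,
but it assumes descent for the classical squares underlying all quasi-smooth
derived blow-ups. Locally, these are the {\sl arbitrary base changes} of regular
blow-ups.

Our aim is to show that descent for these base changes is automatic, and so to
prove the original criterion in general. The blow-up formula turns out to be
needed only for unions of two affine spaces.

\begin{defn}
A {\sl double} over a scheme $S$ is a scheme
\[
\Spec R[x_1, \ldots , x_n, z]/(z(z-h)),
\]
where $\Spec R \subset S$ is open, $n \ge 2$ and $h \in R[x_1, \ldots , x_n]$.
Its {\sl standard blow-up} is the blow-up along the regular sequence $x_1, x_2$.
\end{defn}

Let $Sch/S$ denote the category of finitely presented $S$-schemes. The
Mayer--Vietoris property is recalled in \S\ref{sec:MV}. Its {\sl formal}
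version, in which the center of a blow-up is replaced by the tower of its
infinitesimal neighborhoods, is recalled in \S\ref{sec:formal}. Here is the main
result.

\begin{thm}\label{thm:main}
Let $S$ be a quasi-compact and quasi-separated scheme. Let $\sE$ be a presheaf on
$Sch/S$, with values in a stable $\infty$-category $\sC$, which satisfies Zariski
descent.
\begin{enumerate}
\item[$(i)$] $\sE$ has the Mayer--Vietoris property for all abstract blow-ups if
and only if it has this property for closed covers and for the standard blow-ups
of doubles.
\item[$(ii)$] Theorem~\ref{thm:Haes} holds with the field replaced by any
Noetherian scheme.
\item[$(iii)$] Let $S$ be Noetherian and let $\sC$ have countable limits. Suppose
that $\sE$ has the formal Mayer--Vietoris property for finite abstract blow-ups,
and the Mayer--Vietoris property for blow-ups along regular sequences of length
two. Then $\sE$ has the formal Mayer--Vietoris property for all abstract blow-ups.
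\end{enumerate}
\end{thm}

For $\sC$ the category of pro-spectra, $(iii)$ is a criterion for
pro-$cdh$-descent. We assume no finiteness of dimension, no connectivity and no
extension of $\sE$ to derived schemes. The doubles in $(i)$ cannot be replaced by
smooth schemes (Example~\ref{exm:sharp}). The method also gives a presentation of
the Grothendieck group of varieties over any field (Theorem~\ref{thm:proj}).

The new step is Lemma~\ref{lem:double}, along with its formal analogue,
Lemma~\ref{lem:fdouble}. Restricting a regular blow-up to a hypersurface may
destroy its regularity. But the hypersurface is the intersection of the two
sheets of a {\sl flat} double cover, and flat base change preserves regularity.
Doubles of this kind are classical in relative $K$-theory \cite[\S 4]{Milnor},
and they are used for cycles with modulus in \cite{BK}.

We should be clear about the scope of the theorem. It gives no new vanishing for
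$K$-theory itself, where its consequences are known by the derived methods above
(Remark~\ref{remk:K}). It replaces resolution of singularities in the proof of
descent only, and it says nothing about the finiteness statements for which one
needs smooth covers. Resolution in large characteristic has recently been
announced by Perry and Schreieder \cite{PS}, who also report an anonymous
formalized proof in all positive characteristics. We use neither. Our theorem
applies also to bases, such as non-excellent ones, over which resolution is false.

\section{Mayer--Vietoris squares}\label{sec:MV}
In this section, we fix our terminology and collect some standard facts. The base
$S$ is quasi-compact and quasi-separated. Schemes and closed subschemes are
finitely presented over $S$ unless we say otherwise. Presheaves take values in
$\sC$ and vanish on the empty scheme.

Let $Q$ be a Cartesian square
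\begin{equation}\label{eqn:Q}
\xymatrix{
Y' \ar[r] \ar[d] & X' \ar[d]^{p} \\
Y \ar[r] & X.}
\end{equation}
A presheaf $\sE$ has the {\sl Mayer--Vietoris property} for $Q$ if the square
$\sE(Q)$ is Cartesian. In that case, if three of its corners vanish, then so does
the fourth, since $\sC$ is stable. {\sl Zariski descent} means the
Mayer--Vietoris property for covers by two quasi-compact open subschemes. We use
three other classes of squares. All four classes are stable under base change.

We call $Q$ a {\sl closed cover} if $X'$ and $Y$ are closed subschemes which cover
$X$ as a set. Taking $X' = \emptyset$, we see that the Mayer--Vietoris property for
closed covers includes nil-invariance.

We call $Q$ an {\sl abstract blow-up} if $Y$ is a closed subscheme and $p$ is
proper and an isomorphism over $X - Y$. It is {\sl finite} if $p$ is finite. As in
\cite{CHSW}, {\sl $cdh$-descent} means the Mayer--Vietoris property for abstract
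blow-ups and for Nisnevich squares.

For functions $f, g$ on a scheme $T$, the {\sl elementary square} $Q(f,g)$ is the
abstract blow-up of $T$ given by
\[
B(f,g) = \{fv = gu\} \subset \P^1_T, \qquad Z = V(f,g) \subset T,
\]
where $[u:v]$ are the coordinates of $\P^1$. On $B(f,g)$, the ideal $(f,g)$ is
locally generated by $f$ or by $g$. If $f,g$ is a regular sequence, then $B(f,g)$
is the blow-up of $T$ along $Z$.

For any square \eqref{eqn:Q}, we define a presheaf $\sE_Q$ on $Sch/X$ by letting
$\sE_Q(T)$ be the total fiber of $\sE(Q \times_X T)$. Thus $\sE_Q(T) = 0$ if and
only if $\sE$ has the Mayer--Vietoris property for $Q \times_X T$.

\begin{lem}\label{lem:inherit}
If $\sE$ has the Mayer--Vietoris property for a class of squares which is stable
under base change, then so does $\sE_Q$.
\end{lem}
\begin{proof}
The presheaves $T \mapsto \sE(T \times_X W)$, for $W = X, X', Y, Y'$, have this
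property, and $\sE_Q$ is obtained from them by taking fibers.
\end{proof}

\begin{lem}\label{lem:local}
Let $\Phi$ satisfy Zariski descent. If $T$ has an open cover such that $\Phi$
vanishes on every affine open subscheme of every member, then $\Phi(T) = 0$.
\end{lem}
\begin{proof}
We may take the cover to be finite and affine. If $T$ is separated, we induct on
the number of members, using that their intersections are affine. In general,
the same induction works, because a quasi-compact open subscheme of an affine
scheme is separated.
\end{proof}

The one substantial geometric result which we quote is the following consequence
of Raynaud--Gruson flattening.

\begin{thm}[{\cite[Tag 081T]{Stacks}}]\label{thm:RG}
For an abstract blow-up \eqref{eqn:Q}, there is a quasi-coherent ideal
$I \subset \sO_X$ of finite type, with $V(I) \subset Y$ as sets, such that
$\Bl_I X \to X$ factors through $X'$.
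\end{thm}

If $X$ is not Noetherian, $\Bl_I X$ need not be finitely presented.

\section{Descent for elementary squares}
In this section, we pass from the standard blow-ups of doubles to all elementary
squares. For a function $h$ on a scheme $P$, we put
\[
D_h = \{z(z-h) = 0\} \subset \A^1_P.
\]
This is a finite free $P$-scheme of rank two, whatever $h$ may be.

\begin{lem}\label{lem:double}
Let $P$ be affine and let $\Phi$ be a presheaf on $Sch/P$ which has the
Mayer--Vietoris property for closed covers. If $\Phi(D_h) = 0$ for all
$h \in \sO(P)$, then $\Phi(T) = 0$ for every closed subscheme $T \subset P$.
\end{lem}
\begin{proof}
Since $D_0$ is a nilpotent thickening of $P$, we have $\Phi(P) = 0$. The closed
subschemes $\{z = 0\}$ and $\{z = h\}$ cover $D_h$. As $P$-schemes, both are
isomorphic to $P$ and their intersection is $V(h)$. Hence
\[
\xymatrix{
\Phi(D_h) \ar[r] \ar[d] & \Phi(P) \ar[d] \\
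\Phi(P) \ar[r] & \Phi(V(h))}
\]
is Cartesian, and so $\Phi(V(h)) = 0$.

Now let $T = V(h_1, \ldots , h_r)$ with $r \ge 2$. The scheme
$V(h_1h_2, h_3, \ldots , h_r)$ is covered by $V(h_1, h_3, \ldots , h_r)$ and
$V(h_2, h_3, \ldots , h_r)$, whose intersection is $T$. Each of these three schemes
is defined by $r-1$ equations. The lemma follows by induction on $r$.
\end{proof}

\begin{prop}\label{prop:elem}
Let $\sE$ satisfy Zariski descent and have the Mayer--Vietoris property for closed
covers and for the standard blow-ups of doubles. Then it has the Mayer--Vietoris
property for all elementary squares.
\end{prop}
\begin{proof}
Let $f,g$ be functions on $T$. By Lemmas~\ref{lem:inherit} and~\ref{lem:local}, we
may assume that $T$ is affine and lies over an affine open $\Spec R \subset S$.
Choose a closed embedding of $T$ in $P = \A^n_R$ whose first two coordinates are
$f$ and $g$. Let $Q$ be the square $Q(x_1,x_2)$ over $P$, so that
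$Q \times_P T = Q(f,g)$.

For $h \in \sO(P)$, the square $Q \times_P D_h$ is the standard blow-up of a double,
and so $\sE_Q(D_h) = 0$. By Lemma~\ref{lem:inherit}, we can apply
Lemma~\ref{lem:double} to $\sE_Q$. We get $\sE_Q(T) = 0$.
\end{proof}

\section{Descent for abstract blow-ups}
We now pass from the elementary squares to all abstract blow-ups. This is a variant
of the reductions in \cite{KST} and \cite{Khan}, arranged so that only two equations
are used at a time.

\begin{lem}\label{lem:section}
Let $\sE$ have the Mayer--Vietoris property for closed covers and let $Q$ be an
abstract blow-up \eqref{eqn:Q}. If $T \to X$ factors through $Y$ or through $X'$,
then $\sE_Q(T) = 0$.
\end{lem}
\begin{proof}
After base change, we may assume that $T = X$. In the first case $Y = X$ and there is
nothing to prove. In the second case $p$ has a section $s$, which is a closed
embedding. The subschemes $s(X)$ and $Y'$ cover $X'$, and their intersection is
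$s(Y)$. Hence the second map in
\[
\fib\big(\sE(X) \to \sE(Y)\big) \xrightarrow{p^*}
\fib\big(\sE(X') \to \sE(Y')\big) \xrightarrow{s^*}
\fib\big(\sE(X) \to \sE(Y)\big)
\]
is an equivalence. The composite is the identity, so the first map is an
equivalence too.
\end{proof}

\begin{prop}\label{prop:abs}
Let $\sE$ satisfy Zariski descent and have the Mayer--Vietoris property for closed
covers and for elementary squares. Then it has the Mayer--Vietoris property for
every abstract blow-up.
\end{prop}
\begin{proof}
Let $Q$ be an abstract blow-up \eqref{eqn:Q} and put $\Phi = \sE_Q$. By
Lemma~\ref{lem:inherit}, $\Phi$ satisfies the three hypotheses on $\sE$. By
Lemma~\ref{lem:local}, we may assume that $X$ is affine. Let $I = (f_1, \ldots , f_r)$
be as in Theorem~\ref{thm:RG}, and put
\[
H = \{f_iu_j = f_ju_i \ \text{ for all } i,j\} \subset \P^{r-1}_X.
\]

We first show that $\Phi$ vanishes on all $H$-schemes. The blow-up $\Bl_I X$ is closed
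in $H$ and agrees with $H$ over $X - Y$. It is the filtered intersection of the
finitely presented closed subschemes of $H$ which contain it. As $X'$ is finitely
presented over $X$, the map $\Bl_I X \to X'$ extends to one of these, say $W$. Then $W$
and $H \times_X Y$ form a closed cover of $H$. So any $H$-scheme has a closed cover
by a subscheme which maps to $X'$ and one which maps to $Y$. By
Lemma~\ref{lem:section}, $\Phi$ vanishes on both and on their intersection. This proves
our assertion.

We next show by induction on $m \ge 1$ that $\Phi(T) = 0$ whenever $I\sO_T$ is locally
generated by $m$ of the $f_i$. By Lemma~\ref{lem:local}, we may assume that $T$ is
affine and, after renumbering, that $I\sO_T = (f_1, \ldots , f_m)$. If $m = 1$, write
$f_j = c_jf_1$ with $c_1 = 1$. Then $[c_1 : \cdots : c_r]$ makes $T$ an $H$-scheme, and
we are done. If $m \ge 2$, consider the elementary square $Q(f_1,f_2)$ over $T$. On
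each of its other three corners, one can locally omit $f_1$ or $f_2$ from the
generators. So $\Phi$ vanishes on these corners by induction, and hence on $T$.

The case $m = r$ and $T = X$ is the proposition.
\end{proof}

\begin{exm}\label{exm:sharp}
The blow-up formula for smooth schemes does not suffice, even together with descent
for all finite abstract blow-ups. Let $k$ be a field and let $\tau$ be the topology on
$Sch/k$ generated by the Nisnevich squares and the finite abstract blow-ups. These form
a complete and regular $cd$-structure, so $\sE = R\Gamma_\tau(-,\Z)$ has the
Mayer--Vietoris property for them \cite{Voev}. In particular, it has this property for
closed covers.

If $X$ is normal and connected, then for any finite abstract blow-up of $X$, either
$Y = X$ or $p$ has a section. Every $\tau$-cover of a normal scheme is therefore refined
by a Nisnevich cover. It follows that $\sE(X) = R\Gamma_{Nis}(X,\Z) = \Z$ for such $X$.
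Hence $\sE$ has the Mayer--Vietoris property for the blow-up of a smooth scheme along a
smooth center.

Now let $X$ be a small neighborhood of the origin in the surface
$xyz + x^4 + y^4 + z^4 = 0$. It is normal. Its blow-up at the origin is smooth, with
exceptional curve the triangle $E = \{xyz = 0\} \subset \P^2_k$. The Mayer--Vietoris
property for this blow-up would give $H^1_\tau(E,\Z) = 0$. But the cover of $E$ by its
three lines gives $H^1_\tau(E,\Z) = \Z$.
\end{exm}

\section{Formal descent for elementary squares}\label{sec:formal}
In this section and the next, we drop nil-invariance. We assume that $S$ is Noetherian
and that $\sC$ has countable limits.

For a closed subscheme $Y \subset X$ with infinitesimal neighborhoods $Y_n$, we put
\[
\sE_c(X,Y) = \fib\big(\sE(X) \to \lim_n \sE(Y_n)\big).
\]
Any cofinal sequence of closed subschemes supported on $Y$ gives the same limit. So
$\sE_c$ is a functor of the pair formed by a scheme and a closed subset. For an
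$X$-scheme $T$, we write $\sE_c(T,Y)$ for $\sE_c(T, T \times_X Y)$. Given an abstract
blow-up $Q$ as in \eqref{eqn:Q}, we define a presheaf on $Sch/X$ by
\[
\widehat{\sE}_Q(T) = \fib\big(\sE_c(T,Y) \to \sE_c(T \times_X X', Y)\big).
\]
We say that $\sE$ has the {\sl formal Mayer--Vietoris property} for $Q$ if
$\widehat{\sE}_Q(X) = 0$. We name the following two conditions.
\begin{enumerate}
\item[(F)] Zariski descent holds, and the formal Mayer--Vietoris property holds for
finite abstract blow-ups.
\item[(R)] The Mayer--Vietoris property holds for $Q(f,g)$ whenever $f,g$ is a regular
sequence on an affine scheme.
\end{enumerate}
Since limits commute with each other, the proof of Lemma~\ref{lem:inherit} shows that
$\widehat{\sE}_Q$ inherits from $\sE$ the ordinary or formal Mayer--Vietoris property for
any class of squares stable under base change. In particular, it inherits (F).

The first lemma compares the blow-ups along powers of a regular sequence. This device
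is taken from \cite{KST}.

\begin{lem}\label{lem:powers}
If $\sE$ satisfies {\rm (F)} and {\rm (R)}, it has the formal Mayer--Vietoris property
for $Q(f,g)$ whenever $f,g$ is a regular sequence on an affine scheme $T$.
\end{lem}
\begin{proof}
Put $Z_m = V(f^{2^m}, g^{2^m})$ and $B_k = B(f^{2^k}, g^{2^k})$. The map
$[u:v] \mapsto [u^2:v^2]$ gives a finite $T$-morphism $B_k \to B_{k+1}$, which is an
isomorphism over $T - Z_0$. We have a map of inverse systems indexed by $(k,m)$,
\[
\fib\big(\sE(T) \to \sE(Z_m)\big) \to
\fib\big(\sE(B_k) \to \sE(B_k \times_T Z_m)\big).
\]
It is an equivalence for $k = m$ by (R), because powers of a regular sequence form a
regular sequence. The diagonal is cofinal, so $\sE_c(T,Z_0) \to \lim_k \sE_c(B_k,Z_0)$ is
an equivalence. By (F), the transition maps of the last tower are equivalences. Hence
$\sE_c(T,Z_0) \to \sE_c(B_0,Z_0)$ is an equivalence.
\end{proof}

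Without nil-invariance, a single double no longer computes anything useful. We use the
doubles along all the powers of $h$ together.

\begin{lem}\label{lem:fdouble}
Let $P$ be affine and let $\Phi$ be a presheaf on $Sch/P$ which satisfies {\rm (F)} and
vanishes on all finite free $P$-schemes. Then for any $h \in \sO(P)$, the presheaf
\[
\Phi^h(W) = \lim_m \Phi\big(W \times_P V(h^m)\big)
\]
has the same two properties.
\end{lem}
\begin{proof}
Condition (F) is inherited as above. Let $W$ be finite and free over $P$, and put
\[
D(n) = W \times_P D_{h^n} = \{z(z-h^n) = 0\} \subset \A^1_W.
\]
These are finite free $P$-schemes. Multiplication by $h$ on $\A^1_W$ gives maps
$D(n) \to D(n+1)$. They are compatible with the two sections
$\sigma, \sigma' : W \to D(n)$ given by $z = 0$ and $z = h^n$.

The map $(\sigma,\sigma') : W \amalg W \to D(n)$ is finite, and it is an isomorphism where
$h$ is invertible. Since $\Phi$ vanishes on its source and on its target, (F) says that
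$\Phi^h(D(n)) \to \Phi^h(W) \oplus \Phi^h(W)$ is an equivalence. Hence so is
\begin{equation}\label{eqn:two}
(\sigma^*, \sigma'^*) : \lim_n \Phi^h(D(n)) \to \Phi^h(W) \oplus \Phi^h(W).
\end{equation}

We now compute the left side by taking the limits in the other order. Let the subscript
$m$ denote base change to $V(h^m)$. The transition map $D(n)_m \to D(n+m)_m$ is
multiplication by $h^m = 0$. It is thus the projection to $W_m$ followed by $\sigma$. So
the sequence
\[
W_m \xrightarrow{\sigma} D(m)_m \to W_m \xrightarrow{\sigma} D(2m)_m \to W_m \to \cdots
\]
has both the constant sequence $W_m$ and the sequence $\{D(jm)_m\}_j$ as cofinal
subsequences. Therefore $\sigma^* : \lim_n \Phi(D(n)_m) \to \Phi(W_m)$ is an equivalence.
Taking the limit over $m$, we find that the first component of \eqref{eqn:two} is an
equivalence by itself. The second summand on the right must then be zero, that is,
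$\Phi^h(W) = 0$.
\end{proof}

\begin{prop}\label{prop:felem}
If $\sE$ satisfies {\rm (F)} and {\rm (R)}, it has the formal Mayer--Vietoris property for
all elementary squares.
\end{prop}
\begin{proof}
Let $f,g$ be functions on $T$, which we may take to be affine by Lemma~\ref{lem:local}.
Put $Z = V(f,g)$ and $P = \A^2_T$, with coordinates $s,t$. We compare the two presheaves
\[
\Psi = \widehat{\sE}_{Q(f,g)} \ \text{ on } Sch/T, \qquad
\Phi = \widehat{\sE}_{Q(f+s,\, g+t)} \ \text{ on } Sch/P.
\]
We have to show that $\Psi(T) = 0$. The sequence $f+s, g+t$ is regular on every finite free
$P$-scheme, so $\Phi$ vanishes on these by Lemma~\ref{lem:powers}. Applying
Lemma~\ref{lem:fdouble} with $h = s$ and then with $h = t$, we get
\begin{equation}\label{eqn:thick}
\lim_m \Phi(T_m) = 0, \qquad \text{where } T_m = V(s^m,t^m) \subset P.
\end{equation}

We claim that the towers $\Phi(T_m)$ and $\Psi(T_m)$ are equivalent. Let $B_m$ and $B'_m$ be
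the schemes $B(f+s,g+t)$ and $B(f,g)$ formed over $T_m$. Since $s$ and $t$ are nilpotent
on $T_m$, the two centers have the same complement $U_m$, namely the inverse image of
$T - Z$. Let $C_m$ be the schematic closure of $U_m$ in
\[
B_m \times_{T_m} B'_m \subset \P^1_{T_m} \times_{T_m} \P^1_{T_m}.
\]
The maps $[f+s:g+t]$ and $[f:g]$ agree on $(U_m)_{\red}$. So $C_m$ is contained in the
diagonal as a set. The projections $C_m \to B_m$ and $C_m \to B'_m$ are thus proper and
injective, hence finite. They are isomorphisms over $U_m$. By (F), the natural maps
\[
\Phi(T_m) \to \fib\big(\sE_c(T_m,Z) \to \sE_c(C_m,Z)\big) \leftarrow \Psi(T_m)
\]
are equivalences. The embedding $T_m \subset T_{m+1}$ carries $C_m$ into $C_{m+1}$, so these
are maps of towers. This proves the claim.

By \eqref{eqn:thick}, we now have $\lim_m \Psi(T_m) = 0$. The projections $T_m \to T$ and
the equality $T_1 = T$ make $\Psi(T)$ a retract of this limit. Hence $\Psi(T) = 0$.
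\end{proof}

\section{Formal descent for abstract blow-ups}
The induction of Proposition~\ref{prop:abs} has to be modified in the formal setting,
because the number of generators of an ideal may grow on a thickening. We count the
generators on the reduced scheme instead.

\begin{prop}\label{prop:fabs}
Let $\sE$ satisfy {\rm (F)} and have the formal Mayer--Vietoris property for elementary
squares. Then it has this property for every abstract blow-up.
\end{prop}
\begin{proof}
Let $Q$ be an abstract blow-up \eqref{eqn:Q}. The presheaf $\Phi = \widehat{\sE}_Q$ inherits
the hypotheses on $\sE$. We may assume that $X$ is affine. Let $I = (f_1, \ldots , f_r)$ be
as in Theorem~\ref{thm:RG}. We show by induction on $m \ge 1$ that $\Phi(T) = 0$ whenever
$I\sO_{T_{\red}}$ is locally generated by $m$ of the $f_i$. The case $m = r$ will prove the
proposition. By Lemma~\ref{lem:local}, we may assume that $T$ is affine and that
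$I\sO_{T_{\red}} = (f_1, \ldots , f_m)$.

Let $m = 1$. Let $U \subset T$ be the inverse image of $X - Y$ and let $\overline{U}$ be its
reduced closure. Then $f_1$ is a unit on $U$, and hence a non-zero-divisor on
$\overline{U}$. So $\overline{U}$ maps to $\Bl_I X$, and thus to $X'$. This gives a closed
embedding of $\overline{U}$ in $T' = T \times_X X'$, whose image contains the points of the
open subscheme $U \subset T'$. The schematic closure $C$ of $U$ in $T'$ is supported on this
image, so it is finite over $T$. By (F), both $\sE_c(T,Y) \to \sE_c(C,Y)$ and
$\sE_c(T',Y) \to \sE_c(C,Y)$ are equivalences. Hence $\Phi(T) = 0$.

Let $m \ge 2$. Put $B = B(f_1,f_2)$ and let $Z_n \subset T$ be the infinitesimal
neighborhoods of $V(f_1,f_2)$. The formal Mayer--Vietoris property of $\Phi$ gives a
Cartesian square
\[
\xymatrix{
\Phi(T) \ar[r] \ar[d] & \lim_n \Phi(Z_n) \ar[d] \\
\Phi(B) \ar[r] & \lim_n \Phi(B \times_T Z_n).}
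\]
On the reduced subschemes of $B$, $Z_n$ and $B \times_T Z_n$, one can locally omit $f_1$ or
$f_2$ from the generators. So the other three corners vanish by induction, and
$\Phi(T) = 0$.
\end{proof}

\begin{remk}\label{remk:K}
Let $\sC$ be the category of pro-objects in bounded above spectra, and regard
non-connective $K$-theory as a presheaf with values in $\sC$ through its Postnikov tower.
Condition (R) is Thomason's blow-up formula \cite{Thomason}. Condition (F) follows from
Zariski descent and pro-excision for Noetherian rings; this is the finite case in
\cite[\S 5]{KST}. Propositions~\ref{prop:felem} and~\ref{prop:fabs} thus recover
\cite[Theorem~A]{KST} from these results about ordinary schemes.
\end{remk}

\section{Descent for projective schemes}
In this section, we show that no Zariski descent is needed for projective schemes. The
argument then applies also to numerical invariants. We say that a function $\mu$ from
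isomorphism classes of schemes to an abelian group, with $\mu(\emptyset) = 0$, has the
Mayer--Vietoris property for \eqref{eqn:Q} if $\mu(X) - \mu(Y) = \mu(X') - \mu(Y')$.

\begin{thm}\label{thm:proj}
Let $k$ be a field. Let $\sE$ be a presheaf, or a function, on projective $k$-schemes which
has the Mayer--Vietoris property for closed covers and for blow-ups along regular
embeddings of codimension two. Then it has this property for all abstract blow-ups of
projective schemes.

Consequently, the Grothendieck group $K_0({\rm Var}_k)$ is presented by the classes of
projective $k$-schemes, subject to $[\emptyset] = 0$ and the Mayer--Vietoris relations for
these two kinds of squares.
\end{thm}

In characteristic zero, one has the finer presentation of Bittner \cite{Bittner} by smooth
projective varieties.

\begin{proof}
For a function, we let $\sE_Q(T)$ be the alternating sum over the corners of
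$Q \times_X T$. Lemmas~\ref{lem:inherit} and~\ref{lem:section} remain valid, as does the rule
that three vanishing corners force the fourth to vanish. We use nothing else, so we treat
the two cases together.

Lemma~\ref{lem:double} holds for a projective scheme $P$, with the same proof, if $h$ runs
through the sections of all line bundles $L$ and $D_h$ is formed in the total space of $L$.
Indeed, every closed subscheme of $P$ is the zero scheme of finitely many such sections.

Let $f_1, f_2$ be sections of line bundles $L_1, L_2$ on a projective scheme $T$. Let $P$ be
the projective completion of the total space of $L_1 \oplus L_2$, and let $Q$ be the blow-up
of $P$ along the zero section. As $D_h$ is flat over $P$, the square $Q \times_P D_h$ is a
blow-up along a regular embedding of codimension two. So $\sE_Q$ vanishes on all closed
subschemes of $P$, and in particular on the graph of $(f_1,f_2)$. We denote the restriction
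of $Q$ to this graph by $Q(f_1,f_2)$. These squares are stable under base change in $T$, and
we have shown that $\sE$ has the Mayer--Vietoris property for them. The proper $T$-scheme in
$Q(f_1,f_2)$ parametrizes the lines in $L_1 \oplus L_2$ which contain $(f_1,f_2)$. On it, the
common zeros of $f_1$ and $f_2$ form the zero scheme of one section of the tautological
line bundle.

Now let $Q$ be any abstract blow-up \eqref{eqn:Q} of projective schemes, and let $I$ be as in
Theorem~\ref{thm:RG}. We show by induction on $m$ that $\sE_Q(T) = 0$ whenever $V(I\sO_T)$ is
the zero scheme of sections $f_1, \ldots , f_m$ of line bundles. If $m = 1$, then $I$ becomes
invertible on the reduced closure of the inverse image of $X - Y$. This closure therefore
maps to $X'$. Together with $T \times_X Y$, it forms a closed cover of $T$, and
Lemma~\ref{lem:section} gives $\sE_Q(T) = 0$. If $m \ge 2$, the induction hypothesis applies
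to the other three corners of $Q(f_1,f_2)$. Taking $T = X$ proves the first assertion.

Let $G$ be the group given by the stated presentation. It maps to $K_0({\rm Var}_k)$, and we
construct the inverse. For a quasi-projective scheme $U$, choose an open embedding in a
projective scheme $X$, with complement $Y$, and put $[U] = [X] - [Y] \in G$. Two such
embeddings are dominated by the closure of $U$ in their product. By the first assertion,
applied to the function $X \mapsto [X] \in G$, the class $[U]$ is thus well defined. If
$Z \subset U$ is closed, with closure $\overline{Z}$ in $X$, then
\[
[U - Z] = [X] - [Y \cup \overline{Z}]
= [X] - [Y] - [\overline{Z}] + [Y \cap \overline{Z}] = [U] - [Z].
\]
Since $K_0({\rm Var}_k)$ is presented by the quasi-projective schemes and these scissor
relations, we obtain the required inverse.
\end{proof}

\noindent
{\bf Proof of Theorem~\ref{thm:main}:}
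The sufficiency in $(i)$ follows from Propositions~\ref{prop:elem} and~\ref{prop:abs}.
Conversely, suppose that $\sE$ has the Mayer--Vietoris property for abstract blow-ups. These
include the standard blow-ups of doubles. The case $X' = \emptyset$ shows that $\sE$ is
nil-invariant. Given a closed cover of $X$ defined by ideals $I_1$ and $I_2$, we may therefore
replace $X$ by $V(I_1I_2)$. The closed cover is then an abstract blow-up. This proves $(i)$.

For $(ii)$, it is enough by $(i)$ to check the Mayer--Vietoris property for closed covers. By
Lemmas~\ref{lem:inherit} and~\ref{lem:local}, we may assume that $X = \Spec A$ is affine. The
ideal $I_1 \cap I_2$ is nilpotent, so we may assume by nil-invariance that it is zero. Then
$A \to A/I_1$ maps $I_2$ isomorphically onto an ideal, and the required property is an
instance of excision.

Finally, $(iii)$ follows from Propositions~\ref{prop:felem} and~\ref{prop:fabs}.
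$\hfill\square$

\end{document}
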